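# The asymptotic optimality of the ball, and the Berezin–Li–Yau and Kröger inequalities below exponent one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among all open sets of given volume, those that minimize the sum of the first $k$ Dirichlet eigenvalues, or maximize the sum of the first $k$ Neumann eigenvalues, converge in measure to a ball as $k\to\infty$. The same holds for Riesz means of every order $\gamma\ge1$. We also prove that the Berezin–Li–Yau and Kröger inequalities hold for some Riesz exponent smaller than one on every open set of finite measure, with a remainder of the optimal order. The main tool is the averaged variational principle.

## 1. Introduction

Let $d\ge2$, and let $\Omega\subset\mathbb R^d$ be open with $0<|\Omega|<\infty$. No regularity is assumed. For $\sharp\in\{D,N\}$, let $\lambda_1^\sharp\le\lambda_2^\sharp\le\dots$ be the min–max values of the Dirichlet or Neumann Laplacian. Put
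$$S_\gamma^\sharp(\Omega,\lambda)=\sum_j(\lambda-\lambda_j^\sharp)_+^\gamma,\qquad L_\gamma=L_{\gamma,d}=(2\pi)^{-d}\int_{|\xi|<1}(1-|\xi|^2)^\gamma\,d\xi,$$
and define the *deficits*
$$\mathcal D^D_\gamma(\Omega,\lambda)=L_\gamma|\Omega|\lambda^{\gamma+d/2}-S^D_\gamma(\Omega,\lambda),\qquad \mathcal D^N_\gamma(\Omega,\lambda)=S^N_\gamma(\Omega,\lambda)-L_\gamma|\Omega|\lambda^{\gamma+d/2}.$$
The Neumann deficit may be $+\infty$. We write $B$ for a ball of volume one.

### Previous results

**Inequalities.** Berezin [Be], Li and Yau [LY], and Kröger [Kr] proved that $\mathcal D_\gamma^\sharp\ge0$ for $\gamma\ge1$. Pólya's conjecture is the case $\gamma=0$. Its Dirichlet half is known for special classes, including tiling domains, balls [FLPS] and, by a recent preprint, simply connected planar domains [TW]. For convex sets, Frank and Larson [FL2] proved both inequalities for some $\gamma<1$. To my knowledge, no exponent below one was known for general sets.

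For general sets, a remainder of the correct order was known in the Dirichlet case for $\gamma\ge3/2$ [GLW]. For $\gamma\ge1$ and both boundary conditions, Frank, Larson and Pfeiffer [FLP] obtained a volume-only remainder that is exponentially small in $\sqrt\lambda\,|\Omega|^{1/d}$. See [GJL, WX] for other improvements.

**Optimal shapes.** It is conjectured that minimizers of $\lambda_1^D+\dots+\lambda_k^D$ at fixed volume converge to a ball as $k\to\infty$. Baur [Ba] records this conjecture and shows that the disk fails to be a minimizer for infinitely many $k$. Freitas [Fr] found the leading asymptotics of the minimum.

The corresponding question for Dirichlet and Neumann Riesz means is stated as open in [FL3]. The answer was known among convex sets ($\gamma>0$ if $d=2$, and $\gamma\ge1/2$ if $d\ge3$) and among disjoint unions of convex sets ($\gamma$ above a critical exponent less than one) [La, FL2, FL3].

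### New results

Let $\omega_\Omega(r)=\sup_{|z|\le r}|\Omega\triangle(\Omega+z)|$.

**Theorem A.** There is $\gamma_d\in(0,1)$ such that, for every $\gamma\ge\gamma_d$, both boundary conditions, every open set $\Omega$ of finite measure and every $\lambda>0$,
$$\mathcal D_\gamma^\sharp(\Omega,\lambda)\ \ge\ c\,\lambda^{\gamma+\frac d2}\,\omega_\Omega(\lambda^{-1/2})\ \ge\ c'\min\Big\{|\Omega|\lambda^{\gamma+\frac d2},\ |\Omega|^{\frac{d-1}d}\lambda^{\gamma+\frac{d-1}2}\Big\}.$$
The constants $c,c'>0$ depend only on $d$ and $\gamma$.

**Theorem B.** Let $\gamma\ge1$ and $\sharp\in\{D,N\}$. There is $\sigma=\sigma(d,\gamma,\sharp)\in(0,\infty)$ such that
$$\inf_{\Omega\text{ open},\ |\Omega|=1}\mathcal D^\sharp_\gamma(\Omega,\lambda)=\big(\sigma\operatorname{Per}(B)+o(1)\big)\lambda^{\gamma+\frac{d-1}2}\qquad(\lambda\to\infty).$$
Suppose that $\Lambda_n\to\infty$ and that $\Omega_n$ attains the infimum at $\lambda=\Lambda_n$ up to $o(\Lambda_n^{\gamma+(d-1)/2})$. Then $|(\Omega_n-y_n)\triangle B|\to0$ for suitable $y_n\in\mathbb R^d$.

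**Corollary C.** Let $\Lambda=(k/L_0)^{2/d}$. Over open sets of volume one, the infimum of $\sum_{j\le k}\lambda_j^D$ and the supremum of $\sum_{j\le k}\lambda_j^N$ equal, respectively,
$$\tfrac d{d+2}\,k\Lambda\pm\big(\sigma(d,1,\sharp)\operatorname{Per}(B)+o(1)\big)\Lambda^{\frac{d+1}2}.$$
Any sets that are optimal up to $o(k^{1+1/d})$ converge in measure to $B$ after translations.

The two-term asymptotics for Lipschitz domains [FL1] show that the remainder in Theorem A has the optimal order, and that $\sigma\le\frac14L_{\gamma,d-1}$. We do not decide whether equality holds, and we do not treat Theorem B for $\gamma<1$. Hausdorff convergence cannot hold for all almost optimizers, since one may add a tiny distant ball.

### Method

Buoso, Provenzano and Stubbe [BPS] apply the averaged variational principle of [HS, EHIS] to the functions $\phi e^{i\xi\cdot x}$, where $\phi$ is a mollified indicator function; see also [HPS]. We use these trial functions, and we also replace the plane waves by the eigenfunctions of another domain. This shows that the deficit has an essentially local, nonnegative density. A piece of the boundary of an optimizer, however rough, can then be copied around a nearly round body. No two-term asymptotics for the optimizers are needed.

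Unless stated otherwise, $c,C>0$ depend only on $d$ and $\gamma$. We usually omit $\sharp$.

## 2. The averaged variational principle

We consider operators $H=-\Delta+V$ in $L^2(U)$, with quadratic form $q$, of two types.

* *Dirichlet type:* $U$ is an open set of finite measure in $\mathbb R^d$ or in a flat cubic torus of side at least one, $V\ge0$ is bounded, and the form domain is $H_0^1(U)$.
* *Neumann type:* $U\subset\mathbb R^d$ is open of finite measure, $V=0$, and the form domain is $H^1(U)$.

Let $0\le t\le2$ be such that $\operatorname{Tr}(t-H)_+<\infty$. With real orthonormal eigenfunctions $u_j$, extended by zero, set
$$\rho_t=\sum_{\lambda_j<t}(t-\lambda_j)u_j^2,\qquad \mathfrak n_t=\sum_{\lambda_j<t}u_j^2,\qquad w(t)=L_1t^{1+d/2}.$$
For Dirichlet type, heat kernel domination gives $\mathfrak n_t(x)\le e^2e^{-H}(x,x)\le C$.

A *cutoff* is a real, bounded Lipschitz function. If $\phi$ is a cutoff and $U\cap\{\phi\ne0\}\subset U'$, then multiplication by $\phi$ maps $H_0^1(U)$ into $H^1_0(U')$ and $H^1(U')$ into $H^1(U)$. To see this, approximate $\phi$ by $(|\phi|-\varepsilon)_+\operatorname{sgn}\phi$. Testing the eigenvalue equation with $\phi^2u_j$ gives
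$$q[\phi u_j]=\lambda_j\|\phi u_j\|^2+\|u_j\nabla\phi\|^2.\tag{1}$$

Suppose that a family $(f_p)$ satisfies Bessel's inequality $\int|\langle g,f_p\rangle|^2dp\le\|g\|^2$, and that each $\phi f_p$ is in the form domain. The averaged variational principle states that
$$\int\phi^2\rho_t\ge\int\big(t\|\phi f_p\|^2-q[\phi f_p]\big)\,dp.\tag{2}$$
Indeed, the integrand on the right is at most $\sum_j(t-\lambda_j)_+|\langle\phi u_j,f_p\rangle|^2$.

**Lemma 1.** Let $\phi$ be a cutoff. In (a) and (b), assume $U\subset\mathbb R^d$ and $V=0$.

(a) If $H$ is of Neumann type, or if $\phi=0$ off $U$, then $\int\phi^2\rho_t\ge w(t)\int_U\phi^2-C\int_U|\nabla\phi|^2$.

(b) If $H$ is of Dirichlet type, or if $\phi=0$ off $U$, then $\int\phi^2\rho_t\le w(t)\int_U\phi^2+\int|\nabla\phi|^2\mathfrak n_t$.

(c) Let $H,H'$ be of Dirichlet type. Suppose that $U\cap\{\phi\neq0\}\subset U'$ and that $V=V'$ on $U\cap\{\phi\neq0\}$. Then $\int\phi^2\rho'_t\ge\int\phi^2\rho_t-C\int_U|\nabla\phi|^2$.

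*Proof.* For (a), use (2) with $f_\xi=(2\pi)^{-d/2}e^{i\xi\cdot x}$, $|\xi|^2<t$. For (c), apply (2) to $H'$ with the family $(u_j)_{\lambda_j<t}$, and use (1).

In (b) we have $\phi u_j\in H^1(\mathbb R^d)$. With the unitary Fourier transform, (1) gives
$$\int\phi^2\rho_t-\int|\nabla\phi|^2\mathfrak n_t=\int(t-|\xi|^2)\sum_{\lambda_j<t}|\widehat{\phi u_j}(\xi)|^2d\xi .$$
By Bessel's inequality the sum is at most $(2\pi)^{-d}\int_U\phi^2$. ∎

For the Laplacian on $\Omega$, define the *deficit density*
$$\nu_{\Omega,t}=\pm\big(w(t)1_\Omega-\rho_{\Omega,t}\big),$$
with $+$ for Dirichlet and $-$ for Neumann conditions. Then $\int\nu_{\Omega,t}=\mathcal D_1(\Omega,t)$. By Lemma 1, every cutoff satisfies
$$\int\phi^2\nu_{\Omega,t}\ge-C\int_\Omega|\nabla\phi|^2.\tag{3}$$

## 3. The deficit controls a perimeter

**Proposition 2.** For both boundary conditions, $\mathcal D_1(\Omega,1)\ge c\,\omega_\Omega(1)$.

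As in [FLP], we estimate the terms discarded in the classical proofs. The frequency splitting below is in the spirit of [FLLS].

Write $\mathcal D=\mathcal D_1(\Omega,1)$, which we may assume finite. Let $\Pi$ be the Fourier projection onto $\{|\xi|<1\}$, let $k$ be its convolution kernel, and put $k_y=k(\cdot-y)$. Then
$$\int k^2=L_0,\qquad\int|\nabla k|^2=L_0-L_1,\qquad k(x)\ge L_0/2\ \text{ for }|x|\le1.$$

*Proof in the Dirichlet case.* For $y\in\Omega$, let $f_y=\sum_{\lambda_j<1}u_j(y)u_j-k_y$. Then $\|f_y\|\le\mathfrak n_1(y)^{1/2}+L_0^{1/2}\le C$. As a function of $y$ in $L^2(\Omega)$,
$$\hat f_y(\xi)=\sum_j\big(1_{\lambda_j<1}-1_{|\xi|<1}\big)\hat u_j(\xi)u_j(y).$$
Parseval's identity therefore gives
$$\mathcal D=\sum_j\int(1-|\xi|^2)_+|\hat u_j|^2-\sum_{\lambda_j<1}\int(1-|\xi|^2)|\hat u_j|^2=\int_\Omega\int\big|1-|\xi|^2\big|\,|\hat f_y(\xi)|^2\,d\xi\,dy.$$

Split $f_y=f_y'+f_y''$, where $f_y'$ contains the frequencies with $|1-|\xi|^2|<\delta$. By Cauchy–Schwarz, $\|f_y'\|_\infty\le C\sqrt\delta$. Fix $\delta=\delta(d)$ so that this is at most $L_0/4$.

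If $x\notin\Omega$ and $|x-y|\le1$, then $f_y(x)=-k(x-y)$, so $|f_y''(x)|\ge L_0/4$. Consequently
$$\mathcal D\ge\delta\int_\Omega\|f_y''\|^2dy\ge c\int_{|z|\le1}|\Omega\triangle(\Omega+z)|\,dz.$$
The function $z\mapsto|\Omega\triangle(\Omega+z)|$ is subadditive. For $|z|\le1$, write $z=(z/2+z')+(z/2-z')$ and average over $|z'|\le1/2$. This bounds $\omega_\Omega(1)$ by a constant times the last integral. ∎

*Proof in the Neumann case.* Extend $A=(1-H)_+$ by zero to $L^2(\mathbb R^d)$. Then
$$0\le A\le1_\Omega,\qquad\langle f,Af\rangle\ge\int_\Omega\big(|f|^2-|\nabla f|^2\big)\quad\text{if }f|_\Omega\in H^1(\Omega).\tag{4}$$
Applying (4) to plane waves gives $\operatorname{Tr}(\Pi A)\ge L_1|\Omega|$. Hence, with $\Pi^\perp=1-\Pi$,
$$\|A^{1/2}\Pi^\perp\|_{\rm HS}^2\le\mathcal D.\tag{5}$$
Let $v=1_\Omega*k^2$, so that $0\le v\le L_0$ and $|\nabla v|\le C$. Put $a=L_1/8$, $b=L_0-L_1/2$ and $M=\{a\le v\le b\}$. Note that $2a<b$.

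*Step 1: $|\{v>b\}\setminus\Omega|\le C\mathcal D$.* Since $A^{1/2}1_{\Omega^c}=0$, (5) gives
$$\int_{\Omega^c}\langle k_y,Ak_y\rangle\,dy=\|A^{1/2}\Pi1_{\Omega^c}\|_{\rm HS}^2\le\mathcal D.$$
If $v(y)>b$, then (4) gives $\langle k_y,Ak_y\rangle\ge v(y)-L_0+L_1\ge L_1/2$.

*Step 2: $|M|\le C\mathcal D$.* Let $g_y(x)=e^{-|x-y|/2}$. We claim that $\|\Pi^\perp Ag_y\|\ge c(d)>0$ for $y\in M$.

If not, then after translations there are sets $\Omega_n$ with $0\in M_n$ such that $f_n=A_ng_0$ satisfies $\|\Pi^\perp f_n\|\to0$. Along a subsequence, $f_n\rightharpoonup f$ in $L^2$ and $1_{\Omega_n}\to\vartheta$ weak-$*$ in $L^\infty$. The functions $\Pi f_n$ converge pointwise and boundedly to $\Pi f$. Thus $f=\Pi f$ is real analytic, and $f_n\to f$ in $L^2_{\rm loc}$.

Since $f_n=0$ off $\Omega_n$, we get $(1-\vartheta)f=0$. Since $\int\vartheta k^2\le b<L_0$, we have $\vartheta<1$ on a set of positive measure. Hence $f=0$. On the other hand, (4) gives
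$$\langle g_0,f_n\rangle\ge\tfrac34\int_{\Omega_n}g_0^2\to\tfrac34\int\vartheta g_0^2,$$
which is positive because $\int\vartheta k^2\ge a$. This contradiction proves the claim.

Convolution with $g_0$ is bounded on $L^2$, so
$$c^2|M|\le\int\|\Pi^\perp Ag_y\|^2dy\le\|g_0\|_{L^1}^2\|\Pi^\perp A\|_{\rm HS}^2\le C\mathcal D.$$

*Step 3: $|\Omega\cap\{v<a\}|\le C\mathcal D$.* Let $\chi=\min\{1,(2-v/a)_+\}$. Its gradient is bounded and vanishes off $M$. By Lemma 1(a), (4) and (5),
$$L_1\int_\Omega\chi^2-C|M|\le\|A^{1/2}\chi1_\Omega\|_{\rm HS}^2\le2\mathcal D+2\|1_\Omega\Pi\chi1_\Omega\|_{\rm HS}^2=2\mathcal D+2\int_\Omega\chi^2v .$$
The last term is at most $\frac12L_1\int_\Omega\chi^2$. Hence $\int_\Omega\chi^2\le C\mathcal D$.

Finally, let $u=\min\{1,(v-a)_+/(b-a)\}$. The three steps give
$$\omega_\Omega(1)\le2\|u-1_\Omega\|_{L^1}+\|\nabla u\|_{L^1}\le C\mathcal D.\qquad∎$$

## 4. Almost monotonicity and the proof of Theorem A

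Pólya's conjecture says that $\mathcal D_1(\Omega,t)$ is nondecreasing in $t$. We prove the following substitute.

**Proposition 3.** For both boundary conditions, all $t>0$ and $0<s\le1$,
$$\mathcal D_1(\Omega,(1-s)t)\le(1+Cs^{1/5})\,\mathcal D_1(\Omega,t),\qquad C=C(d).$$

Let $N(H,t)$ be the number of eigenvalues below $t$. Set $h_H=\rho_1-\rho_{1-s}$ and $h_0=w(1)-w(1-s)\le Cs$. Then $\int h_H=\int_{1-s}^1N(H,t)\,dt$. For Dirichlet type, $0\le h_H\le Cs$.

**Lemma 4.** Let $V\ge0$ be bounded with compact support. On all sufficiently large tori,
$$\int h_{-\Delta+V}\ge\int h_{-\Delta}-Cs^{2/5}\int V.$$

*Proof.* Let $A$ and $X_0$ be the compressions of $-\Delta$ and $V$ to the span of the plane waves with $|\xi|<1$. Each diagonal entry of $X_0$ in this basis is the mean of $V$, so $\operatorname{Tr}X_0\le C\int V$.

Put $\delta=s^{2/5}$, $\tau=s^{3/5}$ and $X=X_01(X_0\le\tau)$. The rank of $X_0-X$ is at most $\tau^{-1}\operatorname{Tr}X_0$. By min–max,
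$$N(-\Delta+V,t)\ge N(A+X,t)-C\tau^{-1}\textstyle\int V.\tag{6}$$
Let $a=1-s$ and $E=1(A+X\ge a)$. We have
$$\operatorname{Tr}(1-A-X)_+\ge\operatorname{Tr}(1-A)_+-\operatorname{Tr}X,\qquad\operatorname{Tr}(a-A-X)_+\le\operatorname{Tr}(a-A)_+-\operatorname{Tr}X(1-E).$$
Subtracting gives
$$\int_a^1N(A+X,t)\,dt\ge\int_a^1N(A,t)\,dt-\operatorname{Tr}XE.\tag{7}$$

Let $F=1(A\ge a-\delta)$. If $Ae=\mu e$ and $(A+X)e'=\mu'e'$, then $(\mu'-\mu)\langle e,e'\rangle=\langle e,Xe'\rangle$. Hence $\|(1-F)E\|_{\rm HS}^2\le\delta^{-2}\operatorname{Tr}X^2$, and so
$$\operatorname{Tr}XE=\|X^{1/2}E\|_{\rm HS}^2\le2\operatorname{Tr}X_0F+2\tau^2\delta^{-2}\operatorname{Tr}X_0 .$$
On large tori, counting lattice points gives $\operatorname{Tr}X_0F\le C(s+\delta)\int V$. Combining this with (6) and (7) proves the lemma. ∎

*Proof of Proposition 3.* By scaling, take $t=1$. We may assume $\mathcal D_1(\Omega,1)<\infty$. Put $p=\omega_\Omega(1)$. By Proposition 2, it suffices to show
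$$\mathcal D_1(\Omega,1-s)-\mathcal D_1(\Omega,1)=\pm\Big(\int_{1-s}^1N(-\Delta_\Omega^\sharp,t)\,dt-h_0|\Omega|\Big)\le Cps^{1/5}.\tag{8}$$

For $\ell\ge1$, let $\theta$ be a standard mollification of $1_\Omega$ at scale $\ell$. Then
$$\|\theta-1_\Omega\|_{L^1}\le\omega_\Omega(\ell)\le2\ell p,\qquad|\nabla\theta|\le C/\ell,\qquad|\{\tfrac14<\theta<\tfrac34\}|\le8\ell p.\tag{9}$$
The open set $G=\{\theta>1/2\}$ is bounded. Put $\phi=\min\{1,(4\theta-2)_+\}$ and $\psi=\min\{1,(2-4\theta)_+\}$. Then $\phi=0$ off $G$ and $\psi=0$ on $G$. By (9),
$$|G\triangle\Omega|+\int|\phi^2-1_\Omega|+\int(1-\phi^2-\psi^2)\le C\ell p,\qquad\int\big(|\nabla\phi|^2+|\nabla\psi|^2\big)\le Cp/\ell .$$

*Dirichlet case.* Let $H$ be the Dirichlet Laplacian on $U=\Omega\cup G$. Use domain monotonicity, Lemma 1(b) at energy $1$, and Lemma 1(a) at energy $1-s$:
$$\int_{1-s}^1N(-\Delta^D_\Omega,t)\,dt\le\int\phi^2h_H+Cs\int_U(1-\phi^2)\le h_0|\Omega|+Cp(\ell^{-1}+s\ell).$$
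Taking $\ell=s^{-1/2}$ gives (8).

*Neumann case.* Let $V=1_{G\setminus\Omega}$. Let $H_1=-\Delta+V$ on $G$ with Dirichlet conditions. Let $H_2=-\Delta+V$ and $H_3=-\Delta$ on a large torus, and write $h_i=h_{H_i}$.

For $u\in H_0^1(G)$ and $t\le1$,
$$\int_\Omega(|\nabla u|^2-tu^2)\le\int_G(|\nabla u|^2+Vu^2-tu^2).$$
Hence $N(-\Delta_\Omega^N,t)\ge N(H_1,t)$. Lemma 1(c), used in both directions, gives
$$\Big|\int\phi^2(h_1-h_2)\Big|+\Big|\int\psi^2(h_2-h_3)\Big|\le Cp/\ell.$$
Together with Lemma 4, this yields
$$\int\phi^2(h_2-h_3)=\int(h_2-h_3)-\int\psi^2(h_2-h_3)-\int(1-\phi^2-\psi^2)(h_2-h_3)\ge-Cp(s^{2/5}\ell+\ell^{-1}).$$
The function $h_3$ is constant and tends to $h_0$ as the torus grows. Therefore
$$\int_{1-s}^1N(-\Delta_\Omega^N,t)\,dt\ge\int\phi^2h_1\ge h_0|\Omega|-Cp(s^{2/5}\ell+\ell^{-1}).$$
Taking $\ell=s^{-1/5}$ gives (8). ∎

*Proof of Theorem A.* By scaling, take $\lambda=1$. For $0<\gamma<1$ and $E\ge0$, direct integration shows
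$$(1-E)_+^\gamma=\gamma(1-E)_++\gamma(1-\gamma)\int_0^1s^{\gamma-2}\big[(1-E)_+-(1-s-E)_+\big]ds.$$
If $\mathcal D_1(\Omega,1)=\infty$, then $\mathcal D_\gamma(\Omega,1)=\infty$. Otherwise, apply this identity to $E=\lambda_j$ and to $E=|\xi|^2$. For $4/5<\gamma<1$, Proposition 3 gives
$$\begin{aligned}\mathcal D_\gamma(\Omega,1)&=\gamma\mathcal D_1(\Omega,1)+\gamma(1-\gamma)\int_0^1s^{\gamma-2}\big[\mathcal D_1(\Omega,1)-\mathcal D_1(\Omega,1-s)\big]ds\\&\ge\gamma\Big(1-C(d)\frac{1-\gamma}{\gamma-4/5}\Big)\mathcal D_1(\Omega,1).\end{aligned}$$
Choose $\gamma_d\in(4/5,1)$ so that the factor in parentheses is at least $1/2$ on $[\gamma_d,1)$. Proposition 2 then gives the first inequality for these $\gamma$.

For $\gamma\ge1$ we have
$$\mathcal D_\gamma(\Omega,1)=\int\mathcal D_1(\Omega,t)\,\alpha(dt),\tag{10}$$
where $\alpha=\delta_1$ if $\gamma=1$, and $\alpha(dt)=\gamma(\gamma-1)(1-t)^{\gamma-2}dt$ on $(0,1)$ otherwise. Proposition 2 and scaling give $\mathcal D_1(\Omega,t)\ge ct^{1+d/2}\omega_\Omega(1)$ for $t\le1$. The first inequality follows.

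For the second, let $r_0$ be the radius of a ball of volume $2|\Omega|$. The mean of $|\Omega\cap(\Omega+z)|$ over $|z|\le r_0$ is at most $|\Omega|/2$. Hence $|\Omega|\le\omega_\Omega(r_0)\le\lceil r_0\rceil\omega_\Omega(1)$. ∎

## 5. Copying a piece of boundary

Fix $\gamma\ge1$ and $\sharp$. With $\alpha$ as in (10) and $\beta=(d-1)/d$, put
$$\mathcal D(\Omega)=\mathcal D_\gamma(\Omega,1),\qquad\nu_\Omega=\int\nu_{\Omega,t}\,\alpha(dt),\qquad\sigma=\limsup_{v\to\infty}\frac{\inf_{|\Omega|=v}\mathcal D(\Omega)}{\operatorname{Per}(B)\,v^\beta}.$$
Theorem A gives $\sigma>0$.

Let $K$ be an open convex polytope of volume one, and let $K_T=TK$ for $T\ge1$. The Neumann heat kernel of $K$ is at most $C_Kt^{-d/2}$ for times $t\le1$ [Da, §2.4]. So $\mathfrak n_2\le C_K$ on $K_T$ for both boundary conditions. Every cutoff $\chi$ then satisfies
$$\int\chi^2\nu_{K_T,t}\le C_K\int_{K_T}\big(|\nabla\chi|^2+\chi^21_{\{\operatorname{dist}(\cdot,\partial K_T)<1\}}\big).\tag{11}$$
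To see this, put $\psi=\min\{1,\operatorname{dist}(\cdot,K_T^c)\}$. Apply Lemma 1(a) or (b) to $\chi\psi$, and use $|\nu_{K_T,t}|\le C_K$ for the remaining weight $\chi^2(1-\psi^2)$.

In particular, a cube of volume $v\ge1$ has $\mathcal D\le Cv^\beta$. Thus $\sigma<\infty$.

Write $Q_r=\{|x|_\infty<r\}$ and $\mathbb H=\{x_d<0\}$. Call $\kappa\ge0$ *attainable* if there are $s\in(0,1]$ and $C_0$ with the following property. For every $\delta>0$ there are $R>1/\delta$ and an open set $\Omega$ of finite measure, with $\mathcal D_1(\Omega,1+s)<\infty$, such that:

* **(C1)** $|(\Omega\triangle\mathbb H)\cap Q_R|\le\delta R^d$.
* **(C2)** For all cutoffs with $\chi^2+\tilde\chi^2=1$ and $\chi=0$ off $Q_R$,
$$\int\chi^2\nu_\Omega\le(\kappa+\delta)(2R)^{d-1}+C_0\int|\nabla\tilde\chi|^2.$$
* **(C3)** $\int_{Q_{2R}}\rho_{\Omega,1+s}\le C_0R^d$.

**Proposition 5.** Every attainable $\kappa$ satisfies $\kappa\ge\sigma$.

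Cutting a rough Neumann domain can create arbitrarily many low eigenvalues. We will seal the cut with the following plates.

**Lemma 6.** Let $I\subset\mathbb R^{d-1}$ be an open cube and $\eta'>0$. There are $\tau>0$ and an open set $\mathcal P$, with $I\times(-\tau,\tau)\subset\mathcal P\subset I\times(-1,1)$, such that $\int_{\mathcal P}u^2\le\eta'\int_{\mathcal P}|\nabla u|^2$ for all $u\in H^1(\mathcal P)$ of mean zero.

*Proof.* Take $\mathcal P=\{x'\in I,\ |x_d|<\tau_0e^{-|x'|^2/\eta'}\}$, and put $\tilde u(x',y)=u(x',\tau_0e^{-|x'|^2/\eta'}y)$. Lebesgue measure becomes a multiple of the product measure $e^{-|x'|^2/\eta'}dx'dy$ on $I\times(-1,1)$.

The Gaussian factor has Poincaré constant at most $\eta'/2$, since $I$ is convex. The other factor has Poincaré constant at most $1$. By tensorization, the variance of $\tilde u$ is at most the mean of $\frac{\eta'}2|\nabla'\tilde u|^2+|\partial_y\tilde u|^2$. This expression is at most $(\eta'/2+O(\tau_0))|\nabla u|^2$. Take $\tau_0$ small. ∎

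*Proof of Proposition 5.* Fix a polytope $K$ as above and $\varepsilon\in(0,1/2)$. Fix an integer $\ell\ge3$ such that $\eta:=(\pi/(2\ell))^2\le s/30$.

In this proof, $C$ may depend on $K,s,C_0$, but not on $\varepsilon,\ell,\delta,T$. The symbol $o(1)$ refers to $\delta\to0$ with $K,\varepsilon,\ell$ fixed.

**Step 1: a good shell.** On $\Omega$, let $e=\sum_{\lambda_j<1+s/2}(u_j^2+|\nabla u_j|^2)$. Since $\mathfrak n_{1+s/2}\le(2/s)\rho_{1+s}$, (C3) and (1) give $\int_{Q_R}e\le CR^d$.

For small $\delta$, there are at least $\varepsilon R/(4\ell)$ disjoint shells
$$Z=\{a<|x|_\infty<a+2\ell\}\Subset Q_R$$
with integer $a\ge(1-\varepsilon)R$. By averaging and (C1), one of them satisfies
$$|(\Omega\triangle\mathbb H)\cap Z|=o(1)R^{d-1},\qquad\int_Ze\le C\ell R^{d-1}/\varepsilon.\tag{12}$$

Let $\vartheta$ equal $0$ on $Q_{a+\ell}$, equal $\pi/2$ off $Q_{a+2\ell}$, and be affine in $|x|_\infty$ in between. Put $\chi=\cos\vartheta$ and $\tilde\chi=\sin\vartheta$. Then
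$$|\nabla\chi|^2+|\nabla\tilde\chi|^2\le\eta1_Z,\qquad\eta|Z|\le CR^{d-1}/\ell.\tag{13}$$

**Step 2: the competitor.** Define
$$\Omega^*=\begin{cases}(\Omega\cap Q_{a+2\ell})\cup(\mathbb H\setminus\overline{Q_a})&\text{if }\sharp=D,\\(\Omega\cap Q_{a+2})\cup(\mathbb H\setminus\overline{Q_a})\cup W&\text{if }\sharp=N.\end{cases}$$
To construct $W$, cover each open face of $Q_{a+2}$ by open $(d-1)$-cubes of side $\ell$ contained in that face, with bounded overlap. Place a plate from Lemma 6 over each cube, and let $W$ be the union of the plates. There are at most $C(R/\ell)^{d-1}\le CR^{d-1}/\ell$ of them.

Take $\eta'$ to be a small dimensional multiple of $\eta$. Then
$$\int_Wu^2\le\frac\eta2\int_W|\nabla u|^2\quad\text{if $u$ has mean zero on every plate.}\tag{14}$$
The thickness $\tau$ depends only on $d$ and $\ell$, and we may assume $1/\tau\in\mathbb N$. We have
$$\Gamma:=\{a+2-\tau<|x|_\infty<a+2\}\subset W\subset Q_{a+3}\setminus\overline{Q_{a+1}}.$$
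In both cases, $\Omega^*=\Omega$ in $Q_a$ and $\Omega^*=\mathbb H$ off $Q_{a+2\ell}$.

For large $T$, lay a grid of side $2R$ on each facet of $K_T$. Discard the cells within distance $C_KR$ of the boundary of that facet. The remaining cells are the midsections of $J$ disjoint rigid copies of $Q_R$. In each copy, $K_T$ coincides with the corresponding copy of $\mathbb H$. Moreover,
$$J(2R)^{d-1}=\operatorname{Per}(K)T^{d-1}+O(T^{d-2}).$$
Here and below, $O(\cdot)$ refers to $T\to\infty$ with everything else fixed.

In each cube, replace $\mathbb H$ by $\Omega^*$. This gives a bounded open set $\Omega'$ with $|\Omega'|=T^d+O(T^{d-1})$.

Let $\chi_1,\dots,\chi_J$ be the copies of $\chi$. Let $\chi_0$ equal the copy of $\tilde\chi$ in each cube and $1$ elsewhere, so that $\sum_{i=0}^J\chi_i^2=1$. We claim that, uniformly for $0\le t\le1$,
$$\mathcal D_1(\Omega',t)\le J\int\chi^2\nu_{\Omega,t}+\int\chi_0^2\nu_{K_T,t}+JR^{d-1}\Big(\frac C{\varepsilon\ell}+o(1)\Big).\tag{15}$$

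**Step 3: proof of (15), Dirichlet case.** We have $\Omega\cap\{\chi\neq0\}\subset\Omega^*$ and $K_T\cap\{\chi_0\ne0\}\subset\Omega'$. Apply Lemma 1(c) with each $\chi_i$, sum, and use (13):
$$S_1(\Omega',t)\ge J\int\chi^2\rho_{\Omega,t}+\int\chi_0^2\rho_{K_T,t}-CJR^{d-1}/\ell.$$
Also,
$$|\Omega'|\le J\int_\Omega\chi^2+\int_{K_T}\chi_0^2+J|(\Omega\triangle\mathbb H)\cap Z|.$$
With (12), these give (15).

**Step 4: proof of (15), Neumann case.** Put $Z^*=Z\cap\Omega^*$ and
$$\zeta(x)=\min\big\{1,\ \tau^{-1}\max(a+2-|x|_\infty,\,-x_d,\,0)\big\}.$$
Then $\zeta=1$ on $Q_a$ and $\Omega\cap\{\zeta\ne0\}\subset\Omega^*$. So $u\mapsto g=\zeta u$ maps $H^1(\Omega^*)$ into $H^1(\Omega)$.

We first find $M\le(C/\ell+o(1))R^{d-1}$ linear conditions on $u$ which imply
$$\begin{aligned}\|u\|^2_{L^2(Z^*)}&\le\|g\|^2_{L^2(Z\cap\Omega)}+\eta\|u\|_{H^1(Z^*)}^2,\\ \|\nabla g\|^2_{L^2(Z\cap\Omega)}&\le\|\nabla u\|^2_{L^2(Z^*)}+\eta\|u\|_{H^1(Z^*)}^2.\end{aligned}\tag{16}$$

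The set $Y=(Z\cap\mathbb H)\cup\Gamma\subset Z^*$ is, up to a null set, a union of open cubes of side $\tau$. Let
$$F=Y\cap\big[(\Omega\triangle\mathbb H)\cup\{-\tau<x_d<0\}\big].$$
By (12) and $R>1/\delta$, we have $|F|=o(1)R^{d-1}$. The definitions show that, almost everywhere,
$$\zeta1_\Omega=1\ \text{ on }Z^*\setminus(W\cup F),\qquad\nabla\zeta=0\ \text{ on }(Z\cap\Omega)\setminus F.\tag{17}$$

Let $b=(\eta\tau/3)^2$. Subdivide $Y$ into equal cubes with Poincaré constant at most $b/2$; their size depends only on $d$ and $\ell$. Require $u$ to have mean zero on each plate, and on each small cube in which $F$ has density greater than $b/2$. There are $o(1)R^{d-1}$ such cubes.

On any small cube $Q$, with $u_Q$ the mean of $u$, we then have
$$\int_{F\cap Q}u^2\le2\int_Q|u-u_Q|^2+2|F\cap Q|u_Q^2\le b\|u\|^2_{H^1(Q)}.$$
With (14) and (17), this gives the first line of (16). It also gives
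$$\|\nabla g\|_{L^2(Z\cap\Omega)}\le\|\nabla u\|_{L^2(Z^*)}+\tau^{-1}\|u\|_{L^2(F)}\le\|\nabla u\|_{L^2(Z^*)}+\tfrac\eta3\|u\|_{H^1(Z^*)},$$
which implies the second line.

Write $\mathcal E_U[f]=\int_U(tf^2-|\nabla f|^2)$. Multiply the two lines of (16) by $t+3\eta$ and $1-3\eta$, respectively, and add. Recall that $t\le1$, and that $g=u$ and $\Omega^*=\Omega$ in $Q_a$. For $u$ vanishing off $Q_{a+2\ell}$, we obtain
$$\mathcal E_{\Omega^*}[u]+\eta\int_{Z^*}u^2\le\mathcal E_\Omega[g]+3\eta\|g\|^2_{H^1(Z\cap\Omega)}.\tag{18}$$

Let $H=-\Delta_\Omega^N$ and $P=1(H<1+s/2)$. For $g'=(1-P)g$, the spectral theorem gives $\mathcal E_\Omega[g']\le-\frac s5\|g'\|_{H^1(\Omega)}^2$. Since $6\eta\le s/5$, it follows that
$$\mathcal E_\Omega[g]+3\eta\|g\|^2_{H^1(Z\cap\Omega)}\le\langle g,(t-H)_+g\rangle+6\eta\|Pg\|_{H^1(Z\cap\Omega)}^2.\tag{19}$$

Now let $(f_m)\subset H^1(\Omega')$ be a finite $L^2$-orthonormal family such that each $\chi_if_m$, $i\ge1$, satisfies the $M$ conditions in its cube. Let $Z'$ be the union of the copies of $Z$. The IMS localization formula and (13) give
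$$\mathcal E_{\Omega'}[f_m]\le\sum_{i=0}^J\Big(\mathcal E_{\Omega'}[\chi_if_m]+\eta\int_{Z'\cap\Omega'}(\chi_if_m)^2\Big).$$

For $i\ge1$, apply (18) and (19) and sum over $m$. By Bessel's inequality, as in (2), the contribution of this $i$ is at most
$$\int\chi^2\rho_{\Omega,t}+6\eta\int_Ze.$$

For $i=0$, note that $\Omega'=K_T$ on $\{\chi_0\ne0\}$. Apply (19) with $K_T,Z'$ in place of $\Omega,Z$. By (1) and $\mathfrak n_2\le C_K$, the analogue of $\int_Ze$ is at most $CJ\ell R^{d-1}$. So this contribution is at most $\int\chi_0^2\rho_{K_T,t}+CJR^{d-1}/\ell$.

By min–max, imposing $JM$ linear conditions lowers $S_1(\Omega',t)=\sup\sum_m\mathcal E_{\Omega'}[f_m]$ by at most $JM$. Using (12), we conclude that
$$S_1(\Omega',t)\le J\int\chi^2\rho_{\Omega,t}+\int\chi_0^2\rho_{K_T,t}+JR^{d-1}\Big(\frac C{\varepsilon\ell}+o(1)\Big).$$
Finally,
$$|\Omega'|\ge J\int_\Omega\chi^2+\int_{K_T}\chi_0^2-J|(\Omega\triangle\mathbb H)\cap Z|.$$
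This proves (15).

**Step 5: conclusion.** The function $\chi_0$ vanishes on each copy of $Q_a$. Thus (11) and (13) give
$$\int\chi_0^2\nu_{K_T,t}\le CJR^{d-1}(\varepsilon+1/\ell)+O(T^{d-2}).$$
Integrate (15) against $\alpha$ and use (C2):
$$\mathcal D(\Omega')\le\operatorname{Per}(K)T^{d-1}\Big(\kappa+C\varepsilon+\frac C{\varepsilon\ell}+o(1)\Big)+O(T^{d-2}).$$

Given any large $v$, choose $T=v^{1/d}-O(1)$ so that $1\le v-|\Omega'|=O(T^{d-1})$. Add a disjoint cube of the missing volume. It contributes $O(T^{(d-1)\beta})$ to the deficit, which is of lower order. Letting $v\to\infty$ gives
$$\sigma\operatorname{Per}(B)\le\operatorname{Per}(K)\Big(\kappa+C\varepsilon+\frac C{\varepsilon\ell}+o(1)\Big).$$
Let $\delta\to0$, then $\ell\to\infty$, then $\varepsilon\to0$. Finally, let $\operatorname{Per}(K)\to\operatorname{Per}(B)$. ∎

## 6. Proof of Theorem B

We use the blow-up method of Fonseca and Müller [FM], and standard facts about sets of finite perimeter [Ma].

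**Proposition 7.** Let $|\Omega_n|=T_n^d\to\infty$. Assume that, for some $s\in(0,1]$,
$$\mathcal D(\Omega_n)+\mathcal D_1(\Omega_n,1+s)=O(T_n^{d-1}).$$
For $i$ in a finite or countable set, suppose that $T_n^{-1}\Omega_n-y_n^i$ converges locally in measure to a set $E^i$ of finite perimeter. Suppose also that $|y_n^i-y_n^j|\to\infty$ for $i\neq j$. Then
$$\liminf_nT_n^{1-d}\mathcal D(\Omega_n)\ge\sigma\sum_i\operatorname{Per}(E^i).$$

*Proof.* Pass to a subsequence realizing the lower limit. For a cutoff $f$, put
$$\Phi_n(f)=T_n^{1-d}\int f(x/T_n)\,\nu_{\Omega_n}(x)\,dx.$$
The numbers $\Phi_n(1)=T_n^{1-d}\mathcal D(\Omega_n)$ are bounded. For $f\ge0$, apply (3) with $\phi^2=f(\cdot/T_n)+T_n^{-1/2}$. This gives, with $C$ depending on the sequence,
$$\Phi_n(f)\ge-C(1+\|\nabla f\|_\infty^2)\,T_n^{-1/2}.\tag{20}$$
Applying (20) to $\|f\|_\infty\pm f$ shows that every cutoff satisfies
$$|\Phi_n(f)|\le\|f\|_\infty\Phi_n(1)+o(1),\tag{21}$$
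uniformly over translates of $f$.

By a diagonal argument and the Riesz representation theorem, there are finite measures $\mu^i\ge0$ such that, along a subsequence,
$$\Phi_n(f(\cdot-y_n^i))\to\int f\,d\mu^i$$
for all compactly supported cutoffs $f$. Apply (20) to $1-\sum_if_i(\cdot-y_n^i)$, for finitely many compactly supported cutoffs $0\le f_i\le1$. This gives
$$\sum_i\mu^i(\mathbb R^d)\le\lim_n\Phi_n(1).$$

It remains to prove $\mu^i(\mathbb R^d)\ge\sigma\operatorname{Per}(E^i)$. Drop the index $i$ and translate so that $y_n=0$. Let $\kappa(x)$ be the density of the absolutely continuous part of $\mu$ with respect to the perimeter measure of $E$.

By De Giorgi's structure theorem and the Lebesgue–Besicovitch theorem, almost every point $x$ of the reduced boundary has the following property. After a rigid motion taking $x$ to $0$,
$$|(E\triangle\mathbb H)\cap Q_r|=o(r^d),\qquad\mu(\overline{Q_r})=(\kappa(x)+o(1))(2r)^{d-1}\qquad(r\to0).$$
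We show that $\kappa=\kappa(x)$ is attainable. Proposition 5 then gives $\kappa(x)\ge\sigma$ almost everywhere, which finishes the proof.

Given $\delta$, choose $r$ and a compactly supported cutoff $0\le\varphi\le1$, equal to $1$ on $Q_r$, such that
$$|(E\triangle\mathbb H)\cap Q_r|<\delta r^d,\qquad\int\varphi^2d\mu<(\kappa+\delta)(2r)^{d-1}.$$
Take $\Omega=\Omega_n$ and $R=rT_n$ with $n$ large. Then (C1) holds.

Put $\varphi_n=\varphi(\cdot/T_n)$. For $\chi,\tilde\chi$ as in (C2), we have $\chi^2=\varphi_n^2-(\varphi_n\tilde\chi)^2$. By (3),
$$\int\chi^2\nu_{\Omega_n}\le T_n^{d-1}\Phi_n(\varphi^2)+C\int|\nabla\tilde\chi|^2+O(T_n^{d-2}),$$
uniformly in $\chi,\tilde\chi$, with $C=C(d,\gamma)$. This gives (C2).

Finally, the proof of (21) applies equally to $\nu_{\Omega_n,1+s}$. Use it with a cutoff between $1_{Q_{2r}}$ and $1_{Q_{3r}}$:
$$\int_{Q_{2R}}\rho_{\Omega_n,1+s}\le w(2)|Q_{3R}|+O(T_n^{d-1}).$$
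This gives (C3) for large $n$, with $C_0$ independent of $\delta$. ∎

*Proof of Theorem B.* By scaling, $\mathcal D_\gamma(\Omega,\lambda)=\lambda^\gamma\mathcal D(\sqrt\lambda\,\Omega)$. Consider any sequence with
$$|\Omega_n|=T_n^d\to\infty,\qquad T_n^{1-d}\mathcal D(\Omega_n)\to\sigma'\operatorname{Per}(B),\qquad\sigma'\le\sigma.$$
It suffices to show that $\sigma'=\sigma$, and that a subsequence of $T_n^{-1}\Omega_n$ converges in measure to $B$ after translations. The first assertion shows that the upper limit defining $\sigma$ is a limit. The second, applied to every subsequence, gives the convergence claim.

*Compactness.* Theorem A gives $\omega_{\Omega_n}(1)\le CT_n^{d-1}$. Use (9) with $\ell=1$, select a level set of $\theta$ by the coarea formula, and rescale. This gives sets $F_n$ with
$$\operatorname{Per}(F_n)\le C,\qquad|F_n\triangle T_n^{-1}\Omega_n|\to0.$$

Let $a_{n,1}\ge a_{n,2}\ge\dots$ be the volumes of $F_n$ in the unit lattice cubes. The Sobolev inequality for $BV$ functions on each cube gives $\sum_ja_{n,j}^\beta\le C$. Since $a_{n,j}\le C/j$,
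$$\sum_{j>j_0}a_{n,j}\le Cj_0^{-1/d}.\tag{22}$$

Pass to a diagonal subsequence along which, for each pair of indices, the difference of the corresponding cube centres is eventually constant or diverges. Choose one centre $y_n^i$ from each class of centres at bounded distance. By $BV$ compactness, along a further subsequence $F_n-y_n^i$ converges locally in measure to a set $E^i$ of finite perimeter. By (22), $\sum_i|E^i|=1$.

*Lower bound.* For $q\in[1/2,1)$, we have $\mathcal D_1(q\Omega,t)=q^{-2}\mathcal D_1(\Omega,q^2t)$. Proposition 3 and (10) give
$$\mathcal D(q\Omega_n)\le q^{-2}\big(1+C(1-q^2)^{1/5}\big)\mathcal D(\Omega_n).$$
Since $\alpha([q,1])>0$, they also give
$$\mathcal D_1(q\Omega_n,1/q)=q^{-2}\mathcal D_1(\Omega_n,q)\le C_q\mathcal D(\Omega_n).$$
So Proposition 7 applies to $q\Omega_n$, with scale $qT_n$, with $1+s=1/q$, and with the same limits $E^i$. Let $q\to1$ and use the isoperimetric inequality:
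$$\sigma'\operatorname{Per}(B)\ge\sigma\sum_i\operatorname{Per}(E^i)\ge\sigma\operatorname{Per}(B)\sum_i|E^i|^\beta\ge\sigma\operatorname{Per}(B).$$

Hence $\sigma'=\sigma$ and equality holds throughout. Since $\sigma>0$ and $\beta<1$, exactly one $E^i$ has positive measure, and it is a ball of volume one. Local convergence together with equality of volumes gives convergence in measure. ∎

## 7. Proof of Corollary C

Let $|\Omega|=1$ and $\gamma=1$. Put
$$A_k=\tfrac d{d+2}k\Lambda,\qquad b_k=\sigma\operatorname{Per}(B)\Lambda^{(d+1)/2},\qquad g(x)=\tfrac d{d+2}-x+\tfrac2{d+2}x^{1+d/2}.$$
Then $b_k=o(k\Lambda)$. The function $g$ is convex and nonnegative, and it vanishes only at $1$.

The sum $\Sigma_k=\sum_{j\le k}\lambda_j$ equals $\max_{\lambda\ge0}(k\lambda-S_1(\Omega,\lambda))$. Therefore
$$\Sigma_k-A_k=\max_{\lambda\ge0}\big(\pm\mathcal D_1(\Omega,\lambda)-k\Lambda\,g(\lambda/\Lambda)\big),\tag{23}$$
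with $+$ in the Dirichlet case. The function being maximized is concave.

*Dirichlet case.* Taking $\lambda=\Lambda$ in (23) gives, uniformly in $\Omega$,
$$\Sigma_k-A_k\ge\mathcal D_1(\Omega,\Lambda)\ge(1-o(1))b_k.\tag{24}$$

Conversely, fix a small $\varepsilon>0$ and choose $\Omega$ almost optimal in Theorem B at energy $(1+\varepsilon)\Lambda$. By Proposition 3,
$$\mathcal D_1(\Omega,\lambda)\le(1+C\varepsilon^{1/5}+o(1))b_k\qquad\text{for }|\lambda/\Lambda-1|\le\varepsilon.$$
For large $k$, the concave function in (23) is negative at $(1\pm\varepsilon)\Lambda$ and nonnegative at $\Lambda$. Its maximum is therefore attained between these two points. Letting $\varepsilon\to0$ gives $\inf\Sigma_k=A_k+(1+o(1))b_k$.

By (24), almost minimizers of $\Sigma_k$ are almost optimal in Theorem B at energy $\Lambda$. Hence they converge to $B$.

*Neumann case.* Here (23) reads
$$A_k-\Sigma_k=\min_{\lambda\ge0}\big(\mathcal D_1(\Omega,\lambda)+k\Lambda\,g(\lambda/\Lambda)\big).$$
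Taking $\lambda=\Lambda$ and using Theorem B gives $\inf_\Omega(A_k-\Sigma_k)\le(1+o(1))b_k$.

Let $\Omega_k$ be almost maximizers of $\Sigma_k$, and let $\Lambda_k'$ attain the minimum above. Both terms in that minimum are nonnegative, so $g(\Lambda_k'/\Lambda)\to0$. Hence $\Lambda_k'/\Lambda\to1$, and
$$(1-o(1))b_k\le\mathcal D_1(\Omega_k,\Lambda'_k)\le A_k-\Sigma_k(\Omega_k)\le(1+o(1))b_k.$$
This proves the asymptotic formula. It also shows that $\Omega_k$ is almost optimal in Theorem B at energy $\Lambda_k'$, so $\Omega_k$ converges to $B$ after translations. ∎
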